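\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{indentfirst}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Prescribed unramified $p$-extensions of a positive proportion of quartic and cubic fields}
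\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that every finite $2$-group is the Galois group of an everywhere unramified extension of a positive proportion of $S_4$-quartic fields. The same holds for every finite $3$-group and cubic fields. In particular, for all $a$ and $r$, a positive proportion of $S_4$-quartic fields have a class group containing $(\Z/2^a)^r$.
\end{abstract}


\section{Introduction}

This paper is concerned with number fields of a fixed degree $d$ which have a prescribed unramified extension, and with counting them as efficiently as possible, that is, with showing that they form a positive proportion of all fields of degree $d$.

The problem comes from the construction of large class groups. For a finite abelian group $A$, let $\rk_m A$ be the largest $r$ such that $(\Z/m)^r$ embeds in $A$. A folklore conjecture \cite[Conj.~1.1]{GLsurvey} predicts that $\rk_m\Cl(K)$ is unbounded on the fields $K$ of degree $d$, for all $d,m>1$. Its quantitative side asks how many fields with discriminant $|d_K|<X$ reach a given rank. Gillibert and Levin \cite{GL}, and then Bilu and Gillibert \cite{BG}, attack both questions by specialising torsion line bundles on curves; see \cite{BCG} for a non-abelian variant. The curves used there give counts which are small powers of $X$, and they give unbounded rank only when $m$ divides $d$.

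When $m$ divides $d$, genus theory applies, and for $d\leq 5$ it yields a positive proportion of fields (see \cite{MT} for cubic fields). Beyond genus theory, Smith \cite{Smith} has determined the distribution of $p^\infty$-class groups in the family of cyclic fields of degree $p$; for odd $p$ this had been done under GRH by Koymans and Pagano \cite{KP}. These families consist of the twists of one Galois module by characters. The families of $S_3$-cubic and $S_4$-quartic fields are of a different kind, because the resolvent field varies. As for non-abelian groups, every finite $p$-group is an unramified Galois group over some number field, as shown in a strong form by Ozaki \cite{Ozaki}. The bounds for the degree of that field in \cite{KNS,Konig} depend on the orders of the elements of the group.

From the main result of this paper we deduce the following statement.

\begin{thm}
\label{intro_theorem}
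Let $(d,p)$ be $(4,2)$ or $(3,3)$, and let $G$ be any finite $p$-group. Fix a signature in degree $d$ with at least one real place. Then there exist $\gg X$ number fields $K$ of degree $d$ and of this signature, with $|d_K|<X$ and with Galois closure of group $S_d$, which admit a Galois extension with group $G$ that is unramified at all finite and infinite places.
\end{thm}

There are $O(X)$ fields of degree $d$ with group $S_d$ and $|d_K|<X$ \cite{DH,Bha}, so the fields of the theorem have positive lower density. Taking $G=(\Z/m)^r$, we obtain the folklore conjecture with the best possible order of magnitude for these families, for every power $m$ of $p$ (Corollary~\ref{rank}). Already for $G=\Z/8$, I know of no earlier result giving a positive proportion of $S_4$-quartic fields.

Two limitations should be stated at once. The method needs $p$ to divide $d$. It therefore says nothing about odd torsion in class groups of quadratic fields, or about the question of \cite{GL} on hyperelliptic Jacobians with large rational torsion. Also, the proportions obtained are effective but extremely small.

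Here is an outline of the proof. Write $S_d=V\rtimes\Gamma$, with $\#V=d$ and $\Gamma=S_{d-1}$, and fix the resolvent $\Gamma$-extension $L/\Q$. The wreath product $P$ of $G$ by $V$ contains one $\Gamma$-stable copy of $V$ for each element of $G$. It suffices to construct a $P$-torsor whose inertia groups lie in conjugates of these copies, all the copies being used. We build it along a central series of $P$. More precisely, we choose disjoint sets of primes $T_1,\dots,T_N$, and we build torsors simultaneously for all the ways of assigning a copy of $V$, or the trivial group, to each $T_i$. The obstructions to each lifting step are then polynomial functions of the assignment, of bounded degree. By Ramsey's theorem, their coefficients become homogeneous after most of the $T_i$ are discarded. If the remaining sets are merged in packets of $\#P$, then the harmful terms acquire binomial multiplicities divisible by $p$, and disappear.

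No prime is ever chosen by Chebotarev's theorem in this process. Any sufficiently large set of split primes will do, and the size required depends on $L$ only through the $p$-ranks of some class groups. This is what allows $L$ to vary. By the theorems of Davenport--Heilbronn and Bhargava, one fixed finite set of primes serves for most resolvents, and the discriminant of $K$ is then a bounded multiple of that of its quadratic or cubic resolvent field.

The idea of solving an embedding problem with very many generators, and then shrinking it in order to kill an obstruction, is due to Shafarevich (see \cite[\S IX.6]{NSW}). His argument rests on the Chevalley--Warning theorem, and it introduces new ramified primes at every step, which we cannot afford. Relations among many twists, combined with arguments of Ramsey type, also underlie Smith's work \cite{Smith17,Smith}.

Section~2 contains the combinatorial lemma and the main result, Theorem~\ref{MainTheorem}, which holds over any number field and for a class of affine groups $V\rtimes\Gamma$. In Section~3 we let the resolvent vary and deduce Theorem~\ref{intro_theorem}.


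\section{Torsors with prescribed inertia}

\subsection{Notation and definitions}
\label{notation}

Throughout, $p$ is a prime, $\Gamma$ is a finite group, and $V$ is a faithful simple $\F_p[\Gamma]$-module with $d$ elements. We make the following hypothesis:
\begin{equation}
\tag{H}
\text{the permutation module $\Map(V,\F_p)$ is a semisimple $\F_p[\Gamma]$-module.}
\end{equation}
This holds whenever $p\nmid\#\Gamma$. It also holds for $V=\F_2^2$ and $\Gamma=\GL_2(\F_2)$, since then $\Map(V,\F_2)\simeq\F_2\oplus\F_2\oplus V$.

Let $k$ be a number field, with absolute Galois group $\G_k$. For each place $v$ of $k$ we fix decomposition and inertia groups $D_v\supseteq I_v$, with the convention that $I_v=D_v$ if $v$ is archimedean. A \emph{$\Gamma$-extension} of $k$ is a Galois extension $L/k$ together with an isomorphism $\Gal(L/k)\simeq\Gamma$. We write $\pi:\G_k\to\Gamma$ for the resulting surjection. For $u\in V$, let $L_u\subseteq L$ be the field fixed by the stabiliser of $u$. We set
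$$
E_L=\prod_{u\in\Gamma\backslash V}L_u
\qquad\text{and}\qquad
\rho(L)=\max_{u\in V}\rk_p\Cl(L_u).
$$
Thus $E_L$ is the \'etale $k$-algebra of degree $d$ attached to the $\G_k$-set $V$.

Let $B$ be a finite group with an action of $\Gamma$, on which $\G_k$ acts through $\pi$. We describe $B$-torsors by continuous $1$-cocycles $z:\G_k\to B$. A map $z$ is a cocycle if and only if $\phi(\sigma)=z(\sigma)\pi(\sigma)$ defines a homomorphism $\phi:\G_k\to B\rtimes\Gamma$. We say that $z$ is \emph{unramified} at $v$ if its class in $H^1(I_v,B)$ is trivial. This means that $\phi$ and $\pi$ are conjugate under $B$ on $I_v$. We say that $z$ is \emph{split} at $v$ if the same holds with $D_v$ in place of $I_v$.

Now fix a finite $p$-group $G$, and put
$$
P=\Map(V,G)\rtimes V,\qquad q=\#P,
$$
where $V$ acts on $\Map(V,G)$ by translation. The action of $\Gamma$ on $V$ induces an action on the $p$-group $P$. For $g\in G$, let $\delta_g\in\Map(V,G)$ take the value $g$ at $0$ and the value $1$ elsewhere. Since $\delta_g$ is fixed by $\Gamma$, the homomorphism
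$$
\iota_g:V\longrightarrow P,\qquad u\longmapsto\delta_g\,u\,\delta_g^{-1}
$$
is $\Gamma$-equivariant. Let $\Omega=G\sqcup\{*\}$, and let $\iota_*:V\to P$ be the trivial homomorphism.

\begin{lem}
\label{series}
There is a chain $P=P_0\supset P_1\supset\dots\supset P_h=1$ of normal subgroups of $P\rtimes\Gamma$ with the following properties.
\begin{enumerate}
\item[$(i)$] The group $A_j=P_j/P_{j+1}$ is central in $P/P_{j+1}$. It is a simple $\F_p[\Gamma]$-module, isomorphic to a direct summand of $\Map(V,\F_p)$.
\item[$(ii)$] For every $j$ and every subgroup $I$ of $\Gamma$, the map on fixed points $P^I\to(P/P_j)^I$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
Take $P_1=\Map(V,G)$. Then $A_0=V$ is a quotient of $\Map(V,\F_p)$, through $f\mapsto\sum_u f(u)u$. Next choose a central series $G=G_0\supset G_1\supset\cdots$ with quotients of order $p$. The group $\Map(V,G)$ acts trivially on $\Map(V,G_i/G_{i+1})\simeq\Map(V,\F_p)$. We refine the chain $\Map(V,G_i)$ by a composition series of this $(V\rtimes\Gamma)$-module. The normal $p$-subgroup $V$ acts trivially on the composition factors, so they are central and are simple $\Gamma$-modules. Every $A_j$ is thus a subquotient of $\Map(V,\F_p)$, and $(i)$ follows from (H).

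For a quotient $\bar G$ of $G$, an element $(f,u)$ of $\Map(V,\bar G)\rtimes V$ is fixed by $I$ exactly when $u$ is fixed and $f$ is constant on the $I$-orbits. Such an element lifts to $P^I$. This proves $(ii)$ when $P_j$ is one of the groups $\Map(V,G_i)$, and the case $j=0$ is trivial.

In the remaining cases $P_j$ lies between some $\Map(V,G_{i+1})$ and $\Map(V,G_i)$, and corresponds to a submodule $W'$ of $W=\Map(V,G_i/G_{i+1})$. Let $b\in(P/P_j)^I$. Its image modulo $\Map(V,G_i)$ lifts to $P^I$, so after dividing by a lift we may assume that $b\in(W/W')^I$. By (H), $W'$ has a $\Gamma$-stable complement in $W$, so $b$ lifts to $W^I$. Finally $W^I$ lifts to $P^I$ by the case already treated.
\end{proof}

We fix such a chain. For $n\geq 1$, consider the group $\Map(\Omega^n,P)$, with pointwise multiplication and pointwise action of $\Gamma$. For $1\leq i\leq n$ we have a $\Gamma$-equivariant homomorphism
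$$
\epsilon_i:V\longrightarrow\Map(\Omega^n,P),\qquad \epsilon_i(u)(x_1,\dots,x_n)=\iota_{x_i}(u).
$$
Let $F(n)$ be the subgroup generated by $\epsilon_1(V),\dots,\epsilon_n(V)$. Let $F_j(n)$ be its image in $\Map(\Omega^n,P/P_j)$, so that $F_0(n)=1$ and $F_h(n)=F(n)$. We still write $\epsilon_i$ for the induced map $V\to F_j(n)$, and we put
$$
B_j(n)=\ker\big(F_{j+1}(n)\longrightarrow F_j(n)\big).
$$

\begin{lem}
\label{functions}
The group $B_j(n)$ is central in $F_{j+1}(n)$, and as a $\Gamma$-module it is a direct sum of copies of $A_j$. For every subgroup $I$ of $\Gamma$, the map $F_{j+1}(n)^I\to F_j(n)^I$ is surjective.
\end{lem}

\begin{proof}
The first assertion holds because $B=B_j(n)$ is a submodule of $\Map(\Omega^n,A_j)$. For the same reason we can write $\Map(\Omega^n,A_j)=B\times B'$ with $B'$ stable under $\Gamma$.

Let $f\in F_j(n)^I$. By Lemma~\ref{series}$(ii)$, applied at each point of $\Omega^n$, it lifts to an $I$-invariant element $f'$ of $\Map(\Omega^n,P/P_{j+1})$. Comparing $f'$ with a lift of $f$ to $F_{j+1}(n)$, we can write $f'=f''b'$, where $f''\in F_{j+1}(n)$ lifts $f$ and $b'\in B'$. For $\gamma\in I$, the element $f''^{-1}\cdot{}^\gamma f''=b'\cdot({}^\gamma b')^{-1}$ lies in $B\cap B'=1$. Hence $f''$ is fixed by $I$.
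\end{proof}

\subsection{Ramsey's theorem}

We use Ramsey's theorem \cite{Ramsey} in the following form, obtained by applying it to subsets of each size in turn.

\begin{thm}[Ramsey]
\label{Ramsey}
Given integers $q,\kappa,l\geq 1$, there is an integer $N$ with the following property. If the subsets of $\{1,\dots,N\}$ with at most $q$ elements are coloured with $\kappa$ colours, then there is a subset $H$ with $l$ elements such that, for each $m\leq q$, all $m$-element subsets of $H$ have the same colour.
\end{thm}

Let $J_1,\dots,J_n$ be pairwise disjoint subsets of $\{1,\dots,N\}$, each with $q=\#P$ elements. For $x\in\Omega^n$, define $\tilde x\in\Omega^N$ by $\tilde x_i=x_c$ if $i\in J_c$, and $\tilde x_i=*$ if $i$ lies in no $J_c$. The formula $(\theta f)(x)=f(\tilde x)$ defines a $\Gamma$-equivariant homomorphism
$$
\theta:F(N)\longrightarrow F(n),
$$
which we call the \emph{merging} attached to $J_1,\dots,J_n$. We have $\theta\circ\epsilon_i=\epsilon_c$ if $i\in J_c$, and $\theta\circ\epsilon_i=1$ if $i$ lies in no $J_c$. A merging induces compatible maps $F_j(N)\to F_j(n)$ and $B_j(N)\to B_j(n)$.

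\begin{lem}
\label{merging}
For all $n,b\geq 1$ there is an integer $N=N(n,b)$ with the following property. Given any elements $w_{i,s}\in F(N)$, for $0\leq i\leq N$ and $1\leq s\leq b$, there is a merging $\theta:F(N)\to F(n)$ such that, for all $s$,
\begin{enumerate}
\item[$(i)$] $\theta(w_{0,s})=1$;
\item[$(ii)$] $\theta(w_{i,s})\in\epsilon_c(V)$ whenever $i\in J_c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R=\F_p[P]$. Its augmentation ideal $\mathfrak m$ is nilpotent and has dimension $q-1$, so $\mathfrak m^q=0$. We view an element $w\in F(N)$ as a function $\Omega^N\to R$. It is a product of factors $\epsilon_i(u)=1+(\epsilon_i(u)-1)$. The function $\epsilon_i(u)-1$ takes values in $\mathfrak m$, depends only on the $i$-th coordinate, and vanishes when this coordinate is $*$. Expanding the product gives an expression
\begin{equation}
\label{expansion}
w(y)=1+\sum_{0<\#Y<q}w^Y(y_Y)\qquad(y\in\Omega^N).
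\end{equation}
Here $Y$ runs through subsets of $\{1,\dots,N\}$, the tuple $y_Y$ lists the $y_i$ with $i\in Y$ by increasing index, and $w^Y:\Omega^{\#Y}\to R$ vanishes whenever one of its arguments is $*$. Fix such an expression for each $w_{i,s}$, and put $w_{i,s}^Y=0$ when $\#Y$ is $0$ or $q$.

To a subset $W=\{i_1<\dots<i_m\}$ with $m\leq q$ we assign as colour the list of functions
$$
w_{0,s}^{W},\qquad w_{i_a,s}^{W},\qquad w_{i_a,s}^{W\setminus\{i_a\}}
\qquad(1\leq s\leq b,\ 1\leq a\leq m).
$$
The number of possible colours is bounded independently of $N$. By Theorem~\ref{Ramsey}, for suitable $N$ there is a homogeneous subset $H$ with $nq$ elements. Cut $H$ into consecutive intervals $J_1<\dots<J_n$ of $q$ elements each, and let $\theta$ be the corresponding merging. When \eqref{expansion} is evaluated at $y=\tilde x$, only subsets $Y\subseteq H$ contribute.

Consider first $w_{0,s}$, and group the subsets $Y\subseteq H$ according to the numbers $m_a=\#(Y\cap J_a)$. Within one group the function $w_{0,s}^Y$ does not depend on $Y$, by homogeneity, and neither does the tuple $\tilde x_Y$. The group has $\prod_a\binom{q}{m_a}$ members. This number is divisible by $p$, since $q$ is a power of $p$ and $0<\sum_a m_a<q$. Hence $\theta(w_{0,s})=1$.

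Now let $i\in J_c$. Group the subsets $Y\subseteq H$ according to the set $Y\cap J_c$ and the numbers $m_a$ for $a\neq c$. These data determine the size of $Y\cup\{i\}$, the position of $i$ in it, and whether $i\in Y$. They therefore determine $w_{i,s}^Y$, and they also determine $\tilde x_Y$. A group now has $\prod_{a\neq c}\binom{q}{m_a}$ members, and this is divisible by $p$ unless $Y\subseteq J_c$. It follows that $\theta(w_{i,s})(x)$ depends only on $x_c$, so we may compute it after replacing all other coordinates by $*$. Write $\theta(w_{i,s})$ as a product of elements of the groups $\epsilon_a(V)$. The replacement deletes the factors with $a\neq c$, and so $\theta(w_{i,s})\in\epsilon_c(V)$.
\end{proof}

\subsection{The main result}

\begin{thm}
\label{MainTheorem}
Let $\Gamma$ and $V$ satisfy {\rm(H)}, and let $G$ be a finite $p$-group. There is an integer $t\geq 1$, depending only on $\Gamma$, $V$ and $G$, for which the following holds. For every number field $k$, every finite set $S$ of finite places of $k$, and every $\rho\geq 0$, there is an integer $M\geq t$ with the property below.

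Let $L/k$ be any $\Gamma$-extension with $\rho(L)\leq\rho$. Let $\Pi$ be any set of $M$ finite places of $k$, outside $S$ and prime to $p$, which split completely in $L(\mu_p)$. Then there exist a subset $T\subseteq\Pi$ with $t$ elements and a field extension $K/k$ of degree $d$ such that:
\begin{enumerate}
\item[$(i)$] the Galois closure of $K/k$ has group $V\rtimes\Gamma$, and the field fixed by $V$ is $L$;
\item[$(ii)$] $K\otimes_k k_v\simeq E_L\otimes_k k_v$ if $v$ is archimedean or lies in $S$, and the relative discriminants satisfy
$$
\mathfrak d_{K/k}=\mathfrak d_{E_L/k}\prod_{v\in T}\mathfrak p_v^{\,d-d/p};
$$
\item[$(iii)$] $K$ has a Galois extension with group $G$ which is unramified at all places, and in which all places above $S$ split completely.
\end{enumerate}
\end{thm}

The point of the statement is that $M$ depends neither on $L$ nor on $\Pi$. The class groups enter only through the next lemma. For a finite $\F_p[\Gamma]$-module $A$, let $H^1_{\rm ur}(k_v,A)$ be the kernel of $H^1(k_v,A)\to H^1(I_v,A)$, and put
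$$
\Ob(A)=\coker\Big(H^1(k,A)\longrightarrow\bigoplus_v H^1(k_v,A)/H^1_{\rm ur}(k_v,A)\Big),
$$
where $v$ runs through all places of $k$. This is an additive functor of $A$.

\begin{lem}
\label{cohomology}
Let $A$ be a direct summand of $\Map(V,\F_p)$. Then the map $H^2(k,A)\to\prod_v H^2(k_v,A)$ is injective, and
$$
\dim_{\F_p}\Ob(A)\leq d\,\big(\rho(L)+[k:\Q]\big).
$$
\end{lem}

\begin{proof}
We may assume that $A=\Map(V,\F_p)$. This is the direct sum, over the factors $E=L_u$ of $E_L$, of the modules induced from the trivial $\G_E$-module $\F_p$. Shapiro's isomorphism is compatible with localisation and with unramified classes. There are at most $d$ factors, and their degrees over $\Q$ add up to $d\,[k:\Q]$. So it is enough to treat the module $\F_p$ over a number field $E$, and to obtain the bound $\rk_p\Cl(E)+[E:\Q]$.

Restriction to $E(\mu_p)$ is injective on $H^2(E,\F_p)$. Over $E(\mu_p)$ this cohomology group is the $p$-torsion of the Brauer group, so the first assertion follows from the Brauer--Hasse--Noether theorem.

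Let $C_E$ be the id\`ele class group. For a place $v$ of $E$, let $U_v$ be the group of local units if $v$ is finite, and $E_v^\times$ otherwise. By class field theory, $\Ob(\F_p)$ is the Pontryagin dual of the kernel of the map of compact groups
$$
\prod_v U_v/U_v^p\longrightarrow C_E/C_E^p.
$$
An element of this kernel is represented by an id\`ele $ay^p$, with $a\in E^\times$ and $y$ an id\`ele. All valuations of $a$ are then divisible by $p$, so $a$ defines a class in the flat cohomology group $H^1(\OO_E,\mu_p)\subseteq E^\times/E^{\times p}$. As $U_v/U_v^p$ injects into $E_v^\times/E_v^{\times p}$, this class determines the element we started from. The bound now follows from Dirichlet's unit theorem and the Kummer sequence
$$
0\longrightarrow\OO_E^\times/\OO_E^{\times p}\longrightarrow H^1(\OO_E,\mu_p)\longrightarrow\Cl(E)[p]\longrightarrow 0.
$$
\end{proof}

We now fix $k$, $S$ and $\rho$. Let $L$ be a $\Gamma$-extension with $\rho(L)\leq\rho$, and let $\Pi$ be a finite set of places as in Theorem~\ref{MainTheorem}, of a size to be determined. For $v\in\Pi$ we have $\pi(D_v)=1$, so cocycles on $D_v$ are homomorphisms, and cohomologous means conjugate. Since $\mu_p\subset k_v$, we can choose a homomorphism
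$$
\chi_v:D_v\longrightarrow V
$$
such that $\chi_v(D_v)=\chi_v(I_v)$ has order $p$. We also choose a Frobenius element $\varphi_v\in D_v$ with $\chi_v(\varphi_v)=0$.

We say that a cocycle $z:\G_k\to F_j(n)$ is \emph{adapted of weight $e$} if there are pairwise disjoint subsets $T_1,\dots,T_n$ of $\Pi$, each with $e$ elements, such that:
\begin{enumerate}
\item[$(a)$] for $v\in T_i$, the restrictions of $z$ and of $\epsilon_i\circ\chi_v$ to $I_v$ are conjugate in $F_j(n)$;
\item[$(b)$] $z$ is unramified at every place outside $T_1\cup\dots\cup T_n$.
\end{enumerate}
If $z$ is adapted of weight $e$ and $\theta$ is a merging, then $\theta\circ z$ is adapted of weight $qe$, with respect to the sets $\bigcup_{i\in J_c}T_i$.

\begin{prop}
\label{lifting}
For $0\leq j\leq h$ and $n\geq 1$ there is an integer $M_j(n)$, independent of $L$ and $\Pi$, such that an adapted cocycle $\G_k\to F_j(n)$ of weight $q^{2j}$ exists whenever $\#\Pi\geq M_j(n)$.
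\end{prop}

\begin{proof}
We use induction on $j$, for all $n$ at once. Since $F_0(n)=1$, we can take $M_0(n)=n$. Suppose that the result holds for some $j<h$. Given $n$, use Lemma~\ref{merging} to define
$$
b=d\,(\rho+[k:\Q]),\qquad N_1=N(n,b),\qquad N_2=N(N_1,q^{2j}),
$$
and set $M_{j+1}(n)=M_j(N_2)$. If $\#\Pi\geq M_{j+1}(n)$, there is an adapted cocycle $z:\G_k\to F_j(N_2)$ of weight $q^{2j}$, with sets $T_1,\dots,T_{N_2}$.

\smallskip
\emph{Step 1: the Frobenius elements.}
For $v\in T_i$, let $z_v$ be a conjugate of $z|_{D_v}$ which equals $\epsilon_i\circ\chi_v$ on $I_v$. Choose a lift $w_v\in F(N_2)$ of $z_v(\varphi_v)$. This gives $q^{2j}$ elements for each index $i$. By Lemma~\ref{merging}$(ii)$ there is a merging $\theta:F(N_2)\to F(N_1)$ such that, for all $v$ in $T'_c=\bigcup_{i\in J_c}T_i$, we have $\theta(w_v)=\epsilon_c(u_v)$ for some $u_v\in V$.

Let $\eta_v:D_v\to V$ be the sum of $\chi_v$ and the unramified homomorphism sending $\varphi_v$ to $u_v$. The homomorphisms $\theta\circ z_v$ and $\epsilon_c\circ\eta_v$ agree on $I_v$ and on $\varphi_v$, so they are equal. Thus the adapted cocycle
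$$
z'=\theta\circ z:\G_k\longrightarrow F_j(N_1)
$$
is conjugate to $\epsilon_c\circ\eta_v$ on the whole of $D_v$, for every $v\in T'_c$.

\smallskip
\emph{Step 2: local lifts.}
For each place $v$ we construct a cocycle $y_v:D_v\to F_{j+1}(N_1)$ which lifts $z'|_{D_v}$. It will be conjugate to $\epsilon_c\circ\chi_v$ on $I_v$ if $v\in T'_c$, and unramified otherwise.

If $v\in T'_c$, we regard $\epsilon_c\circ\eta_v$ as a homomorphism to $F_{j+1}(N_1)$, and conjugate it by a lift of the conjugating element from Step~1.

At any other place $z'$ is unramified. Every element of $F_j(N_1)$ lifts to $F_{j+1}(N_1)$, so we may replace $z'|_{D_v}$ by a cohomologous cocycle, and assume that it is identically $1$ on $I_v$. If $v$ is archimedean, we take the trivial lift. If $v$ is finite, then $z'|_{D_v}$ comes from a cocycle of $D_v/I_v\simeq\widehat\Z$ with values in $F_j(N_1)^{I}$, where $I=\pi(I_v)$. A cocycle of $\widehat\Z$ with values in a finite group is determined by its value at the generator, and this value can be chosen freely. By Lemma~\ref{functions} it lifts to $F_{j+1}(N_1)^{I}$, which gives an unramified lift $y_v$. Note that this covers the places which ramify in $L$, however many there are.

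\smallskip
\emph{Step 3: a global lift.}
Put $B=B_j(N_1)$. Since $B$ is central, the obstruction to lifting $z'$ to $F_{j+1}(N_1)$ is a class in $H^2(k,B)$ \cite[\S I.5.7]{Serre}. By Step~2 this class is locally trivial. As $B$ is a sum of copies of $A_j$, it vanishes by Lemmas~\ref{series} and~\ref{cohomology}. Let $y:\G_k\to F_{j+1}(N_1)$ be a cocycle lifting $z'$.

For each $v$ we have $y_v=\xi_v\cdot y|_{D_v}$, where $\xi_v$ is a cocycle with values in $B$. For all but finitely many $v$, both $y$ and $y_v$ are identically $1$ on $I_v$. So the family $(\xi_v)$ defines an element $o\in\Ob(B)$.

\smallskip
\emph{Step 4: correcting the ramification.}
By Lemma~\ref{cohomology}, the space $\Ob(A_j)$ is spanned by $b$ elements $o_1,\dots,o_b$. The functor $\Ob$ is additive and $B$ is a sum of copies of $A_j$, so we can write
$$
o=\sum_{s=1}^b (f_s)_*\,o_s\qquad\text{with } f_s\in\Hom_\Gamma(A_j,B).
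$$
Fix a nonzero $a\in A_j$, and lift each $f_s(a)$ to $F(N_1)$. By Lemma~\ref{merging}$(i)$, some merging $\theta':F(N_1)\to F(n)$ kills these $b$ lifts. Since $A_j$ is simple, $\theta'\circ f_s=0$ for all $s$, and therefore $\theta'_*\,o=0$.

Hence there is a cocycle $\xi:\G_k\to B_j(n)$ which is cohomologous to $\theta'\circ\xi_v$ on $I_v$, for every $v$. Because $B_j(n)$ is central,
$$
\xi\cdot(\theta'\circ y):\G_k\longrightarrow F_{j+1}(n)
$$
is a cocycle, and on each $I_v$ it is cohomologous to $\theta'\circ y_v$. By Step~2 it is adapted. Two mergings have been made, so its weight is $q^{2j+2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
Let $g_1,\dots,g_n$ be the elements of $G$. We take
$$
t=nq^{2h+1},\qquad N=N(n,\#S+1),\qquad M=\max\{t,M_h(N)\}.
$$
Proposition~\ref{lifting} provides an adapted cocycle with values in $F(N)$. At each $v\in S$ it is unramified, so its restriction to $D_v$ is cohomologous to a cocycle which is identically $1$ on $I_v$. We kill the values of these local cocycles at Frobenius elements by one more application of Lemma~\ref{merging}$(i)$. The result is an adapted cocycle $z:\G_k\to F(n)$ of weight $q^{2h+1}$ which is split at all $v\in S$. By our convention it is also split at the archimedean places. The union $T$ of its sets $T_1,\dots,T_n$ has $t$ elements.

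Let $Q\subseteq P$ be the subgroup generated by all the $\iota_g(V)$. Evaluation at the point $(g_1,\dots,g_n)\in\Omega^n$ maps $F(n)$ onto $Q$, and turns $z$ into a homomorphism
$$
\phi:\G_k\longrightarrow Q\rtimes\Gamma
$$
lifting $\pi$. For $v\in T_i$, the group $\phi(I_v)$ is conjugate under $Q$ to $\iota_{g_i}(\chi_v(I_v))$. For $v\notin T$, the maps $\phi$ and $\pi$ are conjugate under $Q$ on $I_v$, and even on $D_v$ if $v$ is archimedean or lies in $S$.

We claim that $\phi$ is surjective. The image of $\phi(\G_k)\cap Q$ in the Frattini quotient of $Q$ is a $\Gamma$-submodule. For each $g$, its preimage under the map from $V$ induced by $\iota_g$ is a nonzero submodule, hence all of $V$. So this image is the whole Frattini quotient. Therefore $\phi(\G_k)\supseteq Q$, and the claim follows.

Composing $\phi$ with the projection to $V\rtimes\Gamma$ gives a transitive affine action of $\G_k$ on $V$. Let $K$ be the field fixed by the stabiliser of $0$. In other words, $\G_K=\phi^{-1}(\Delta)$, where $\Delta=\Map(V,G)\rtimes\Gamma$. Since $V\rtimes\Gamma$ acts faithfully on $V$, we have $(i)$.

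For $v\notin T$, the affine action and the linear action of $I_v$ on $V$ are isomorphic, so $K$ and $E_L$ have the same discriminant at $v$. At archimedean places and at places of $S$ the two actions of $D_v$ are isomorphic, so the completions agree. For $v\in T$, the algebra $E_L$ is unramified, while in the affine action $I_v$ acts tamely through a group of translations of order $p$, with $d/p$ orbits. This proves $(ii)$.

Finally, since $\Gamma$ fixes $0$, the map
$$
\psi:\Delta\longrightarrow G,\qquad (f,\gamma)\longmapsto f(0)
$$
is a homomorphism. For $g\in G$ and $u\neq 0$, the element $\iota_g(u)\iota_1(u)^{-1}=\delta_g\cdot u\,\delta_g^{-1}u^{-1}$ lies in $Q\cap\Delta$ and is mapped to $g$. So $\psi\circ\phi:\G_K\to G$ is surjective, and defines a Galois extension of $K$ with group $G$.

By the description of $\phi$ on inertia and decomposition groups, $(iii)$ will follow if $\psi$ is trivial on the intersection of $\Delta$ with every conjugate of $V$ and every conjugate of $\Gamma$ in $P\rtimes\Gamma$. A conjugate of a nontrivial element of $V$ acts on $V$ as a nontrivial translation, so it does not lie in $\Delta$. A conjugate of an element of $\Gamma$ has the form $f\alpha f^{-1}$, with $f\in\Map(V,G)$ and $\alpha\in V\rtimes\Gamma$. If it lies in $\Delta$, then $\alpha\in\Gamma$, and $\psi(f\alpha f^{-1})=f(0)f(0)^{-1}=1$.
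\end{proof}

\begin{rmq}
Two features of the group $P$ are essential.
\begin{enumerate}
\item[$(i)$] Lemma~\ref{merging} gives no control over the interaction between primes of the same packet, and in particular between conjugate primes of $L$. This does no harm, because each $\iota_g(V)$ is both abelian and $\Gamma$-stable.
\item[$(ii)$] A place which ramifies in $L$ with index divisible by $p$ might be expected to impose a condition of its own. The number of such places is unbounded for cubic resolvents, so $M$ could then not be uniform. Lemma~\ref{series}$(ii)$ shows that there is no such condition.
\end{enumerate}
\end{rmq}

\subsection{Corollaries}

We first record what Theorem~\ref{MainTheorem} says when the resolvent is fixed.

\begin{cor}
\label{fixed}
Let $\Gamma$, $V$, $G$ and $t$ be as in Theorem~\ref{MainTheorem}, and let $L/k$ be any $\Gamma$-extension. Then the number of extensions $K/k$ of degree $d$, with discriminant of norm less than $X$, which satisfy condition $(i)$ of that theorem and admit an everywhere unramified Galois extension with group $G$, is
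$$
\gg X^{\frac{1}{d-d/p}}\big/(\log X)^{t}.
$$
\end{cor}

\begin{proof}
Apply the theorem with $S=\emptyset$ and $\rho=\rho(L)$. Let $\nu$ be the number of places of norm at most $Y$ which are prime to $p$ and split completely in $L(\mu_p)$. By Chebotarev's theorem, $\nu\gg Y/\log Y$. Every set of $M$ such places contains a set $T$ as in the theorem, and a given $T$ lies in $\binom{\nu-t}{M-t}$ of these sets. So at least
$$
\binom{\nu}{M}\Big/\binom{\nu-t}{M-t}=\binom{\nu}{t}\Big/\binom{M}{t}
$$
different sets $T$ occur. The corresponding fields have distinct discriminants, of norm $O(Y^{t(d-d/p)})$, and the result follows.
\end{proof}

\begin{cor}
\label{examples}
Let $G$ be a finite $p$-group.
\begin{enumerate}
\item[$(i)$] If $p=2$, every cubic field is the resolvent of infinitely many quartic fields with an everywhere unramified $G$-extension.
\item[$(ii)$] If $p$ is odd, every quadratic field is the resolvent of infinitely many dihedral fields of degree $p$ with an everywhere unramified $G$-extension.
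\end{enumerate}
\end{cor}

\begin{proof}
For $(i)$, take $V=\F_2^2$, and let $\Gamma$ be $\GL_2(\F_2)$ or its subgroup of order $3$. For $(ii)$, take $V=\F_p$ and $\Gamma=\{\pm1\}$.
\end{proof}


\section{Applications}

\subsection{Quartic and cubic fields}

In this section $k=\Q$, and $(d,p)$ is $(4,2)$ or $(3,3)$. We take $V=\F_2^2$ and $\Gamma=\GL_2(\F_2)$ in the first case, and $V=\F_3$ and $\Gamma=\{\pm1\}$ in the second. In both cases (H) holds, $\Gamma\simeq S_{d-1}$ and $V\rtimes\Gamma\simeq S_d$.

Let $\mathcal F$ be the set of isomorphism classes of fields of degree $d-1$ with a fixed signature and with Galois closure of group $S_{d-1}$. We order $\mathcal F$ by absolute discriminant. If $L$ is the Galois closure of $F\in\mathcal F$, then
$$
E_L\simeq\Q\times F\qquad\text{and}\qquad\rho(L)=\rk_p\Cl(F).
$$

We need the following statistics. For quadratic fields, $(i)$ and $(ii)$ are elementary and $(iii)$ is due to Davenport and Heilbronn \cite{DH}. For cubic fields, $(i)$ and $(ii)$ are due to Davenport and Heilbronn (see also \cite{BST}), and $(iii)$ to Bhargava \cite{Bha}.

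\begin{thm}[Davenport--Heilbronn, Bhargava]
\label{statistics}
The family $\mathcal F$ has the following properties.
\begin{enumerate}
\item[$(i)$] The number of $F\in\mathcal F$ with $|d_F|<X$ is asymptotic to $cX$, for some $c>0$.
\item[$(ii)$] The fields in which a prime $\ell$ splits completely have density $\ell/(2\ell+2)$ if $d=3$, and $\ell^2/(6\ell^2+6\ell+6)$ if $d=4$. For any finite set of primes, these conditions are independent.
\item[$(iii)$] The upper limit of the average of $\#\Cl(F)[p]$ over $\mathcal F$ is at most $2$.
\end{enumerate}
\end{thm}

Combined with Theorem~\ref{MainTheorem}, this shows that a bounded conductor suffices for nearly all resolvents.

\begin{thm}
\label{almost_all}
Let $G$ be a finite $p$-group, let $S$ be a finite set of primes, and let $\varepsilon>0$. There is a constant $C$ such that every $F\in\mathcal F$, outside a set of upper density at most $\varepsilon$, is the resolvent of a field $K$ of degree $d$ and group $S_d$ with the following properties:
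\begin{enumerate}
\item[$(i)$] $K\otimes\R\simeq\R\times(F\otimes\R)$, and $d_K=d_Ff^2$ for some positive integer $f\leq C$;
\item[$(ii)$] $K$ has an everywhere unramified Galois extension with group $G$, in which all primes above $S$ split completely.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $\rho$ with $2p^{-\rho}\leq\varepsilon/2$. By Theorem~\ref{statistics}$(iii)$, the fields with $\rk_p\Cl(F)>\rho$ have upper density at most $\varepsilon/2$. Let $M$ be the integer which Theorem~\ref{MainTheorem} attaches to $G$, $S$ and $\rho$.

Let $\Pi_0$ be a finite set of primes $\ell\equiv 1\pmod p$ which lie outside $S$. By Theorem~\ref{statistics}$(ii)$, they split completely in $F$ independently, each with density at least $1/11$. So if $\Pi_0$ is large enough, the fields in which fewer than $M$ of them split completely have density at most $\varepsilon/2$. Fix such a set, and let $C$ be the product of its elements.

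Let $F$ lie outside the two exceptional sets, and let $L$ be its Galois closure. Then $\rho(L)\leq\rho$, and $\Pi_0$ contains $M$ primes which split completely in $L(\mu_p)$. Theorem~\ref{MainTheorem} provides $T\subseteq\Pi_0$ and $K$. Since $d-d/p=2$ in both cases, we have $d_K=d_Ff^2$ with $f=\prod_{\ell\in T}\ell\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro_theorem}]
Given the signature $(r_1,r_2)$ with $r_1\geq 1$, let $\mathcal F$ be the family of signature $(r_1-1,r_2)$. Apply Theorem~\ref{almost_all} with $\varepsilon=1/2$. By Theorem~\ref{statistics}$(i)$, its conclusion holds for $\gg X$ fields $F$ with $|d_F|<X/C^2$. The corresponding fields $K$ satisfy $|d_K|<X$. They are pairwise non-isomorphic, because their resolvents are.
\end{proof}

\subsection{Class groups}

Let $\OO_{K,S}$ denote the ring of elements of $K$ which are integral away from a finite set $S$ of rational primes.

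\begin{cor}
\label{rank}
Let $(d,p)$ be $(4,2)$ or $(3,3)$, let $m>1$ be a power of $p$, let $r\geq 1$, and let $S$ be a finite set of primes. In each signature with a real place, there exist $\gg X$ fields $K$ of degree $d$ and group $S_d$, with $|d_K|<X$, such that
$$
\rk_m\Cl(K)\geq\rk_m\Cl(\OO_{K,S})\geq r.
$$
\end{cor}

\begin{proof}
Argue as in the proof of Theorem~\ref{intro_theorem}, with $G=(\Z/m)^r$ and with the set $S$. By class field theory, $G$ is a quotient of $\Cl(\OO_{K,S})$, which is itself a quotient of $\Cl(K)$.
\end{proof}

The proof uses the normal subgroup $V$ of $S_d$, and it produces torsors which are split at infinity. It therefore does not reach totally complex $S_4$-quartic fields, or $S_d$-fields with $d\geq 5$. The first cases left open are the following.

\begin{question}
Does a positive proportion of totally complex $S_4$-quartic fields have an ideal class of order $2^a$, for every $a$? Does a positive proportion of quintic fields have an ideal class of order $25$?
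\end{question}


\end{document}
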